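\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\arsinh}{arsinh}

\title{The Exact Lipschitz Extension Constant of Hyperbolic Space\\ and the Optimal Order under Curvature Pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the least constant $\Lambda(X)$ such that every $1$-Lipschitz map from a subset of an arbitrary metric space into $X$ has a $\Lambda(X)$-Lipschitz extension. For real hyperbolic space we determine it in every dimension: $\Lambda(\Hn)=n\Gamma(n/2)/(\sqrt\pi\,\Gamma((n+1)/2))$. This is the projection constant of Euclidean $n$-space, and no $n$-dimensional Hadamard manifold has a smaller constant. The construction commutes with isometries, and it also yields sharp bounds for equivariant maps, for the energy density of the extension, and for Lipschitz selections of convex sets. For Hadamard manifolds with sectional curvature in $[-b^2,-1]$, we prove $\Lambda(X)\leq C\sqrt{bn}$ with an absolute constant $C$, which is the optimal order in $n$. A bound of the same order holds for Gromov hyperbolic Hadamard manifolds with Ricci curvature bounded below.
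\end{abstract}

\section{Introduction}

The Lipschitz extension problem asks how much the Lipschitz constant of a partially defined map must grow when the map is extended to its whole domain. It is a basic question of metric geometry. Negatively curved targets are of particular interest, since Lipschitz maps into them are used to compare geometric structures~\cite{GK} and to prove volume inequalities~\cite{BCG,BI}. When the domain is unrestricted, the loss is an invariant of the target alone.

For Euclidean targets this invariant is known exactly. The proof extends linear functionals one at a time and then averages them, so it uses the linear structure twice. For negatively curved manifolds, Lang, Pavlovi\'c and Schroeder~\cite{LPS} showed that the invariant is finite, but its value remained undetermined even for hyperbolic space. We compute it for hyperbolic space, and we find its growth with the dimension for every fixed curvature pinching.

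\subsection{Previous Relevant Theories}

For a metric space $X$, let $\Lambda(X)$ be the infimum of all $L$ with the following property: for every metric space $Y$ and every nonempty $A\subset Y$, each $1$-Lipschitz map $f:A\to X$ has an $L$-Lipschitz extension $F:Y\to X$. This is also called the absolute Lipschitz retract constant of $X$. McShane's formula~\cite{McShane} gives $\Lambda(\R)=1$. In higher dimensions the relevant number is
\begin{equation}\label{eq:lambda}
\lambda_n:=n\int_{S^{n-1}}|v_1|\,d\sigma(v)=\frac{n\,\Gamma(n/2)}{\sqrt\pi\,\Gamma((n+1)/2)},
\end{equation}
where $\sigma$ is the uniform probability measure. Thus $\lambda_2=4/\pi$, $\lambda_3=3/2$, and $\sqrt{2n/\pi}\leq\lambda_n\leq\sqrt n$. Gr\"unbaum~\cite{Grunbaum} and Rutovitz~\cite{Rutovitz} identified $\lambda_n$ as the projection constant of Euclidean space. For finite-dimensional normed spaces, projection constants and Lipschitz extension constants agree~\cite{Lindenstrauss,Rieffel}. This gives the first statement below. The second, which we also use, concerns selections.

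\begin{theorem}[\cite{Grunbaum,Rutovitz,Rieffel,PY}]\label{thm:euclid}
For the Euclidean metric, $\Lambda(\R^n)=\lambda_n$. Moreover, a map that assigns to each nonempty compact convex $K\subset\R^n$ a point of $K$ has Lipschitz constant at least $\lambda_n$ with respect to the Hausdorff metric.
\end{theorem}

The basic result for curved targets is the following.

\begin{theorem}[\cite{LPS}]\label{thm:LPS}
A Hadamard manifold $X$ has $\Lambda(X)<\infty$ if it has pinched negative curvature, is homogeneous, or is two-dimensional. In the first case the bound depends only on the dimension and the pinching. In the last case $\Lambda(X)\leq4\sqrt2$.
\end{theorem}

One approach to quantitative bounds uses coverings or random partitions, followed by averaging in the target. Lang and Schlichenmaier~\cite{LSch} developed it for spaces of finite Nagata dimension, and Basso~\cite{Basso} gave explicit constants. Lee and Naor~\cite{LN} obtained bounds that are linear in the doubling dimension. These methods apply very widely, but they are not designed to give exact constants.

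A different line of work restricts the domain. Kirszbraun's theorem extends to nonpositively curved targets when the domain has nonnegative Alexandrov curvature~\cite{LS}, and Gu\'eritaud and Kassel~\cite{GK} developed an equivariant theory for maps between hyperbolic spaces. For arbitrary domains, few exact values are known outside normed spaces and injective spaces. A recent example is Kovalev's sharp universal constant for hyperspaces of convex sets~\cite{Kovalev}. To our knowledge, the literature contains neither the value of $\Lambda(\Hn)$ for $n\geq2$ nor the order of growth of the constant in the pinched case of Theorem~\ref{thm:LPS}.

\subsection{Contributions}

Our main result is the identity $\Lambda(\Hn)=\lambda_n$ (Theorem~\ref{thm:main}). Constant negative curvature therefore has no effect on the extension constant. The proof replaces the Euclidean averaging formula by the zero of a vector field, which is strongly monotone because parallel transport produces nested half-spaces. The same construction gives the sharp constant for equivariant maps (Corollary~\ref{cor:equiv}), a sharp pointwise energy bound (Corollary~\ref{cor:energy}), and an optimal Lipschitz selection of convex sets (Corollary~\ref{cor:select}).

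For variable curvature we prove $\Lambda(X)\leq1500\sqrt{n(1+4b\delta)}$ whenever $X$ is $\delta$-hyperbolic and $\Ric\geq-(n-1)b^2$ (Theorem~\ref{thm:pinched}). In particular, the constant in the pinched case of Theorem~\ref{thm:LPS} has order exactly $\sqrt n$ for each fixed pinching (Corollary~\ref{cor:pinched}). We do not obtain the order $\sqrt n$ for arbitrary Hadamard manifolds.

\subsection{Models and Notation}

Throughout, $n\geq2$. We write $d$ for distances, $d_x$ for the function $d(x,\cdot)$, and $\|\cdot\|_\infty$ for the supremum norm. A Hadamard manifold is a complete, simply connected Riemannian manifold of nonpositive sectional curvature. It is $\delta$-hyperbolic if all points $w,x,x',z$ satisfy
\begin{equation}\label{eq:four}
d(z,w)+d(x,x')\leq\max\{d(z,x)+d(w,x'),\ d(z,x')+d(w,x)\}+\delta.
\end{equation}

We use the hyperboloid model. Let $\ip{x}{y}=-x_0y_0+\sum_{i=1}^nx_iy_i$ on $\R^{n+1}$, and put
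\[
\Hn=\{x:\ip xx=-1,\ x_0>0\},\qquad \calD=\{a:\ip aa=1\},\qquad o=(1,0,\dots,0).
\]
Then $\cosh d(x,y)=-\ip xy$. Each $a\in\calD$ defines an oriented hyperplane $a^\perp\cap\Hn$. The signed distance to it is the $1$-Lipschitz function
\[
s_a(x)=\arsinh\ip xa .
\]
The unit tangent sphere at $x$ is $S_x=\{a\in\calD:\ip ax=0\}$, and $\sigma_x$ is its uniform probability measure. A unit tangent vector is thus identified with the hyperplane to which it is normal.

\subsection{Structure of the Rest of the Paper}

Section~\ref{sec:review} recalls the two constructions that we adapt. Section~\ref{sec:theory} states and discusses the results, and Section~\ref{sec:proofs} proves the upper bounds. Section~\ref{sec:conclusion} lists what remains open. Appendix~\ref{sec:lower} proves the matching lower bounds.

\section{Brief Review of Steiner Points and Barycenters}\label{sec:review}

Let $f:A\to\R^n$ be $1$-Lipschitz. For a unit vector $v$, McShane's formula extends the coordinate $f\cdot v$ to
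\[
\phi_y(v)=\inf_{q\in A}\big[f(q)\cdot v+d(q,y)\big].
\]
The map $F(y)=n\int\phi_y(v)\,v\,d\sigma(v)$ extends $f$ and is $\lambda_n$-Lipschitz. When $\phi_y$ is the support function of a convex body, the same integral is its Steiner point~\cite{PY}. Equivalently, $F(y)$ is the zero of the vector field
\begin{equation}\label{eq:euclidfield}
x\longmapsto\int_{S^{n-1}}\big(\phi_y(v)-x\cdot v\big)\,v\,d\sigma(v).
\end{equation}
Here $\phi_y(v)-x\cdot v$ extends the signed distance to the hyperplane through $x$ with normal $v$. In this form the construction no longer adds points of the target, and it makes sense in $\Hn$.

In variable curvature there are usually no totally geodesic hyperplanes. The barycenter method of Besson, Courtois and Gallot~\cite{BCG} instead minimizes an average of convex functions and differentiates the equation for the minimizer. Burago and Ivanov~\cite{BI} used an exponentially weighted barycenter to retract a function space onto an almost hyperbolic manifold. Both works estimate Jacobians. We use an exponential weight of this kind, let its exponent depend on the distance to the manifold, and estimate the operator norm of the derivative.

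\section{Review and Discussion of the Extension Theory}\label{sec:theory}

We first introduce the hyperbolic counterpart of \eqref{eq:euclidfield}. We then state the exact results for $\Hn$, followed by the results for variable curvature.

\subsection{A Key Quantity: the Steiner Field}

\begin{definition}\label{def:profile}
A \emph{profile} is a continuous function $\phi:\calD\to\R$ such that, for all $a,a'\in\calD$ and $t\geq0$,
\begin{equation}\label{eq:order}
s_a\geq s_{a'}+t\ \text{ on }\Hn\quad\Longrightarrow\quad\phi(a)\geq\phi(a')+t.
\end{equation}
Its \emph{Steiner field} is the continuous vector field
\[
V_\phi(x)=\int_{S_x}\phi(v)\,v\,d\sigma_x(v)\in T_x\Hn.
\]
\end{definition}

\textbf{An example.} For $p\in\Hn$, the function $\phi(a)=s_a(p)$ is a profile. It vanishes on $S_p$, so $V_\phi(p)=0$. At every other point, $V_\phi$ points toward $p$.

\textbf{The role of \eqref{eq:order}.} A profile may be viewed as a list of signed distances from a virtual point to all hyperplanes. The list need not come from an actual point. Condition \eqref{eq:order} only asks that it respect nesting, and this condition survives McShane's formula. Proposition~\ref{prop:center} shows that it forces $V_\phi$ to have a unique zero, which we denote by $\St(\phi)$.

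\subsection{Exact Theory for Hyperbolic Space}

\begin{theorem}\label{thm:main}
Let $Y$ be a metric space, let $A\subset Y$ be nonempty, and let $f:A\to\Hn$ be $1$-Lipschitz. Then
\begin{equation}\label{eq:extension}
F(y)=\St(\phi_y),\qquad\text{where}\quad\phi_y(a)=\inf_{q\in A}\big[s_a(f(q))+d(q,y)\big],
\end{equation}
is a $\lambda_n$-Lipschitz extension of $f$. Every $n$-dimensional Hadamard manifold $X$ has $\Lambda(X)\geq\lambda_n$. Consequently, $\Lambda(\Hn)=\lambda_n$.
\end{theorem}

For example, $\Lambda(\mathbb H^3)=3/2$. Since $\St$ commutes with isometries, a bound on the growth of one orbit can be turned into a pointwise bound for an equivariant map.

\begin{corollary}[Equivariant maps]\label{cor:equiv}
Let a group $G$ act isometrically on a metric space $Y$, and let $\rho:G\to\operatorname{Isom}(\Hn)$ be a homomorphism. Suppose that some $y_0\in Y$, $p_0\in\Hn$, $L>0$ and $C_0\geq0$ satisfy
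\[
d(p_0,\rho(g)p_0)\leq L\,d(y_0,gy_0)+C_0\qquad\text{for all }g\in G.
\]
Then there is a $\rho$-equivariant $\lambda_nL$-Lipschitz map $Y\to\Hn$. The factor $\lambda_n$ cannot be reduced.
\end{corollary}

The map \eqref{eq:extension} may stretch one direction by about $\sqrt{2n/\pi}$, but it cannot stretch many directions at once.

\begin{corollary}[Energy density]\label{cor:energy}
If $Y$ is a connected Riemannian manifold of any dimension, then the map \eqref{eq:extension} satisfies $|dF|_{\mathrm{HS}}^2\leq n$ almost everywhere, where $|\cdot|_{\mathrm{HS}}$ is the Hilbert--Schmidt norm.
\end{corollary}

The identity map of $\Hn$ attains equality. By the arithmetic--geometric mean inequality, $F$ does not increase $n$-dimensional volume. Extensions with this weaker property are known from~\cite{BCG,BI}.

\begin{corollary}[Selections]\label{cor:select}
There is an isometry-equivariant map that assigns to each nonempty compact convex $K\subset\Hn$ a point of $K$ and is $\lambda_n$-Lipschitz with respect to the Hausdorff metric. No selection, equivariant or not, has a smaller Lipschitz constant.
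\end{corollary}

\subsection{Generic Theory for Variable Curvature}

\begin{theorem}\label{thm:pinched}
Let $X$ be an $n$-dimensional Hadamard manifold that is $\delta$-hyperbolic and satisfies $\Ric\geq-(n-1)b^2$, where $b\geq0$. Then
\[
\lambda_n\leq\Lambda(X)\leq1500\sqrt{n(1+4b\delta)}.
\]
\end{theorem}

The product $b\delta$ is invariant under scaling. The theorem allows planes of zero curvature, so it covers the universal cover of every closed nonpositively curved manifold with word-hyperbolic fundamental group. We have made no attempt to optimize the factor $1500$.

If the sectional curvature is at most $-1$, then \eqref{eq:four} holds with an absolute constant $\delta$~\cite[Chapter~III.H.1]{BH}. This gives the following consequence.

\begin{corollary}\label{cor:pinched}
There is an absolute constant $C$ such that every $n$-dimensional Hadamard manifold $X$ with sectional curvature in $[-b^2,-1]$ satisfies $\sqrt{2n/\pi}\leq\Lambda(X)\leq C\sqrt{bn}$.
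\end{corollary}

\section{Proofs of the Main Results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}

Section~\ref{sec:aux} proves two lemmas about signed distances. Section~\ref{sec:reduce} reduces the upper bound to a stability estimate for $\St$, and Section~\ref{sec:stability} proves that estimate. The lower bound is Lemma~\ref{lem:lower}.

\subsubsection{Auxiliary Propositions}\label{sec:aux}

The first lemma is the only place where the geometry of $\Hn$ is essential.

\begin{lemma}\label{lem:nest}
Let $\gamma:[0,\ell]\to\Hn$ be a unit-speed geodesic, let $v_t$ be a parallel unit vector field along $\gamma$, and let $c=\ip{v_t}{\gamma'(t)}$, which does not depend on $t$. If $c\geq0$, then $s_{v_0}\geq s_{v_\ell}+c\ell$ on $\Hn$. If $c\leq0$, then $s_{v_\ell}\geq s_{v_0}+|c|\ell$ on $\Hn$.
\end{lemma}

\begin{proof}
We have $v_t=w+c\gamma'(t)$ for a constant vector $w$ orthogonal to the plane of $\gamma$ in $\R^{n+1}$. Since $\gamma''=\gamma$, every $p\in\Hn$ satisfies
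\[
\frac{d}{dt}\,s_{v_t}(p)=\frac{c\,\ip{p}{\gamma(t)}}{\sqrt{1+\ip{p}{v_t}^2}}=-c\,\frac{\cosh d(p,\gamma(t))}{\cosh s_{v_t}(p)}.
\]
The point $\gamma(t)$ lies on the hyperplane $v_t^\perp$, so $|s_{v_t}(p)|\leq d(p,\gamma(t))$. The last quotient is therefore at least $1$, and integration proves both claims.
\end{proof}

The second lemma supplies the profiles that we need.

\begin{lemma}\label{lem:envelope}
Let $(p_i,c_i)_{i\in I}$ be a nonempty family in $\Hn\times\R$. Suppose that $c_i\geq d(o,p_i)-C_1$ for some $C_1$ and all $i$. Then $\phi(a)=\inf_i[s_a(p_i)+c_i]$ is a profile.
\end{lemma}

\begin{proof}
Since $s_a$ is $1$-Lipschitz, $\phi(a)\geq s_a(o)-C_1$, so $\phi$ is finite. Property \eqref{eq:order} holds for each term and passes to the infimum. For continuity, write
\[
e^{-\phi(a)}=\sup_i\ e^{-c_i}\Big(\sqrt{1+\ip{p_i}{a}^2}-\ip{p_i}{a}\Big).
\]
The function $u\mapsto\sqrt{1+u^2}-u$ is $2$-Lipschitz, and the Euclidean norm of $p_i\in\R^{n+1}$ is at most $e^{d(o,p_i)}$. Each term is thus $2e^{C_1}$-Lipschitz in $a$ for the Euclidean norm, and so is the supremum. As the supremum is positive, $\phi$ is continuous.
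\end{proof}

\subsubsection{Reduction of the Theorem}\label{sec:reduce}

We reduce the upper bound to the following statement.

\begin{proposition}\label{prop:center}
For every profile $\phi$, the field $V_\phi$ has exactly one zero $\St(\phi)$. If $\psi$ is another profile and $x=\St(\psi)$, then
\begin{equation}\label{eq:stable}
d(\St(\phi),\St(\psi))\leq n\,\Big|\int_{S_x}(\phi-\psi)(v)\,v\,d\sigma_x(v)\Big|\leq\lambda_n\|\phi-\psi\|_\infty.
\end{equation}
Moreover, $\St(\phi\circ g^{-1})=g\St(\phi)$ for every isometry $g$ of $\Hn$.
\end{proposition}

Assume the proposition, and fix $y\in Y$ and $q_0\in A$. For all $q\in A$,
\[
d(o,f(q))\leq d(o,f(q_0))+d(q_0,y)+d(q,y).
\]
By Lemma~\ref{lem:envelope}, the function $\phi_y$ in \eqref{eq:extension} is a profile. The triangle inequality gives $\|\phi_y-\phi_{y'}\|_\infty\leq d(y,y')$, so $F$ is $\lambda_n$-Lipschitz by \eqref{eq:stable}.

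Now let $y\in A$. Since $s_a\circ f$ is $1$-Lipschitz, the infimum in \eqref{eq:extension} is attained at $q=y$. Hence $\phi_y(a)=s_a(f(y))$, which vanishes on $S_{f(y)}$. The uniqueness of the zero gives $F(y)=f(y)$.

\subsubsection{Proof of Proposition~\ref{prop:center}}\label{sec:stability}

\textbf{Part I: strong monotonicity.} Let $\gamma$, $v_t$ and $c$ be as in Lemma~\ref{lem:nest}. That lemma and \eqref{eq:order} give, for either sign of $c$,
\[
c\,\big(\phi(v_0)-\phi(v_\ell)\big)\geq c^2\ell.
\]
We integrate over $v_0\in S_{\gamma(0)}$. Parallel transport carries $\sigma_{\gamma(0)}$ to $\sigma_{\gamma(\ell)}$, and the mean of $c^2$ is $1/n$. Therefore
\begin{equation}\label{eq:monotone}
\ip{V_\phi(\gamma(0))}{\gamma'(0)}-\ip{V_\phi(\gamma(\ell))}{\gamma'(\ell)}\geq\frac{\ell}{n}.
\end{equation}

\textbf{Part II: existence and uniqueness.} Apply \eqref{eq:monotone} to geodesics issuing from $o$. It shows that $V_\phi$ points strictly inward along any sphere about $o$ of radius greater than $n|V_\phi(o)|$. By Brouwer's theorem, $V_\phi$ has a zero. Applying \eqref{eq:monotone} to a geodesic between two zeros shows that they coincide. Equivariance follows from uniqueness and the identity $V_{\phi\circ g^{-1}}(gx)=gV_\phi(x)$.

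\textbf{Part III: stability.} Let $\gamma$ run from $\St(\phi)$ to $x=\St(\psi)$. The first term in \eqref{eq:monotone} vanishes, and $V_\psi(x)=0$. Hence
\[
\ell\leq n|V_\phi(x)|=n|V_\phi(x)-V_\psi(x)|,
\]
which is the first inequality in \eqref{eq:stable}. For each $\xi\in S_x$, \eqref{eq:lambda} gives
\[
n\int_{S_x}(\phi-\psi)(v)\,\ip v\xi\,d\sigma_x(v)\leq\lambda_n\|\phi-\psi\|_\infty.
\]
Taking the supremum over $\xi$ proves the second inequality. \qed

\subsection{Proofs of the Corollaries}

The optimality claims in Corollaries~\ref{cor:equiv} and~\ref{cor:select} are proved in Appendix~\ref{sec:lower}.

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
Put $\phi_y(a)=\inf_{g\in G}[s_a(\rho(g)p_0)+L\,d(gy_0,y)]$. The hypothesis gives
\[
L\,d(gy_0,y)\geq d(o,\rho(g)p_0)-d(o,p_0)-C_0-L\,d(y_0,y),
\]
so $\phi_y$ is a profile by Lemma~\ref{lem:envelope}. We have $\phi_{gy}=\phi_y\circ\rho(g)^{-1}$ and $\|\phi_y-\phi_{y'}\|_\infty\leq L\,d(y,y')$. By Proposition~\ref{prop:center}, $y\mapsto\St(\phi_y)$ is the required map.
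\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:energy}]
Fix $\epsilon>0$ and work in a $(1+\epsilon)$-bi-Lipschitz chart of $Y$, with its Euclidean metric. Let $\phi^\theta_y(a)$ be the mollification of $y\mapsto\phi_y(a)$ at scale $\theta$. Averages preserve \eqref{eq:order} and continuity in $a$, so $\phi_y^\theta$ is a profile. Its gradient $g_a(y)$ in $y$ has norm at most $1+\epsilon$, and its second derivatives in $y$ are bounded uniformly in $a$.

The map $F^\theta(y)=\St(\phi_y^\theta)$ is Lipschitz. At a point $y$ of differentiability, put $x=F^\theta(y)$. The first inequality in \eqref{eq:stable} gives, for every vector $w$,
\[
|dF^\theta(w)|\leq n\,\Big|\int_{S_x}\big(g_v(y)\cdot w\big)\,v\,d\sigma_x(v)\Big|.
\]
The coordinates of $\sqrt n\,v$ are orthonormal in $L^2(\sigma_x)$. Bessel's inequality, summed over an orthonormal basis of vectors $w$, therefore yields
\[
|dF^\theta|_{\mathrm{HS}}^2\leq n\int_{S_x}|g_v(y)|^2\,d\sigma_x(v)\leq n(1+\epsilon)^2.
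\]
By \eqref{eq:stable}, $F^\theta\to F$ locally uniformly as $\theta\to0$, with bounded Lipschitz constants. The differentials converge weak-$*$ in coordinates, so the bound passes to $F$ by convexity of the norm. In the metric of $Y$ it reads $|dF|_{\mathrm{HS}}^2\leq n(1+\epsilon)^4$. Let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:select}]
By Lemma~\ref{lem:envelope}, $\phi_K(a)=\min_{p\in K}s_a(p)$ is a profile. The distance $\|\phi_K-\phi_{K'}\|_\infty$ is at most the Hausdorff distance between $K$ and $K'$. It remains to show that $\St(\phi_K)\in K$.

Let $x\notin K$, and let $\xi\in S_x$ point toward the point $p_*$ of $K$ nearest to $x$. For $p\in K\setminus\{p_*\}$, the triangle $xp_*p$ has angle at least $\pi/2$ at $p_*$, so its angle at $x$ is acute. Thus $\ip p\xi>0$ for all $p\in K$. If $v\in S_x$ has $\ip v\xi>0$ and $v'=v-2\ip v\xi\xi$, then $s_v>s_{v'}$ on $K$, and hence $\phi_K(v)>\phi_K(v')$. Pairing $v$ with $v'$ gives $\ip{V_{\phi_K}(x)}{\xi}>0$. So $x$ is not the zero of $V_{\phi_K}$.
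\end{proof}

\subsection{Proof of Theorem~\ref{thm:pinched}}

We first extend into the injective hull of $X$, which stays close to $X$. We then retract a neighborhood of $X$ onto $X$. The lower bound is again Lemma~\ref{lem:lower}.

\subsubsection{Reduction of the Theorem}

For a continuous function $\phi:X\to\R$, put $D(\phi)=\inf_x\|\phi-d_x\|_\infty$, and let $\calN_\Delta=\{\phi:D(\phi)\leq\Delta\}$ carry the supremum metric. The function $D$ is $1$-Lipschitz. Since $\|d_x-d_{x'}\|_\infty=d(x,x')$ and $X$ is proper, the infimum is attained whenever it is finite.

\begin{proposition}\label{prop:retract}
Let $X$ be an $n$-dimensional Hadamard manifold with $\Ric\geq-(n-1)b^2$. Let $\Delta>0$ and $\kappa=n(1+4b\Delta)$. There is a $1500\sqrt\kappa$-Lipschitz map $P:\calN_\Delta\to X$ with $P(d_x)=x$ for all $x\in X$.
\end{proposition}

We recall the standard facts about the injective hull $E(X)$; see~\cite{Isbell} and~\cite[Section~3]{Lang}. It consists of the functions $\phi:X\to\R$ with $\phi(x)=\sup_z[d(x,z)-\phi(z)]$ for all $x$, and it carries the supremum metric. It contains every $d_x$. Its elements are $1$-Lipschitz and satisfy $\|\phi-d_x\|_\infty=\phi(x)$. Every $1$-Lipschitz map from a subset of a metric space into $E(X)$ has a $1$-Lipschitz extension.

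If $X$ is $\delta$-hyperbolic, then $E(X)\subset\calN_\delta$~\cite[Proposition~1.3]{Lang}. We repeat the short argument to fix the constant. Given $\phi\in E(X)$ and $\epsilon>0$, choose $x,x'$ with $\phi(x)+\phi(x')\leq d(x,x')+\epsilon$. Since also $\phi(x)+\phi(x')\geq d(x,x')$, some $z$ on the segment $[x,x']$ has $d(z,x)\leq\phi(x)$ and $d(z,x')\leq\phi(x')$. By \eqref{eq:four}, every $w$ satisfies
\[
d(z,w)+d(x,x')\leq\phi(x)+\phi(x')+\phi(w)+\delta.
\]
Hence $\phi(z)\leq\delta+\epsilon$.

Given a $1$-Lipschitz map $f:A\to X$, we extend $q\mapsto d_{f(q)}$ to a $1$-Lipschitz map $Y\to E(X)$ and compose with $P$, taking $\Delta=\delta$. This proves the theorem from the proposition.

\subsubsection{Auxiliary Propositions}

Put $h=(n-1)b$. Let $\tau>0$ satisfy $\tau\geq4h$, and let $\phi$ be continuous with $D(\phi)<\infty$. Define
\[
\Phi_{\phi,\tau}(x)=\int_X\cosh\big(\tau d(x,z)\big)\,e^{-2\tau\phi(z)}\,dz,
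\]
where $dz$ is the Riemannian volume. Let $\Ex$ and $\|\cdot\|_2$ denote the mean and the $L^2$ norm for the probability measure in $z$ that is proportional to the integrand. Inside these symbols we abbreviate $d=d(x,z)$ and $u=\nabla_xd(x,z)$.

The integrand is smooth in $x$. Hessian and Laplacian comparison give
\[
\nabla^2d\succeq\frac{I-u\otimes u}{d}\qquad\text{and}\qquad\operatorname{tr}\nabla^2d\leq\frac{n-1}{d}+h.
\]
The integrand and its first two derivatives in $x$ are therefore $O(e^{-\tau d})$, locally uniformly in $x$. Spheres have area $O(r^{n-1}e^{hr})$ and $\tau>h$, so $\Phi_{\phi,\tau}$ is finite and of class $C^2$. Moreover,
\[
M:=\frac{\nabla^2\Phi_{\phi,\tau}}{\tau\,\Phi_{\phi,\tau}}\succeq\tau\,\Ex\Big[u\otimes u+\frac{\tanh(\tau d)}{\tau d}\,(I-u\otimes u)\Big].
\]
Using $1/(1+t)\leq\tanh(t)/t\leq1$ and Jensen's inequality, we obtain two lower bounds:
\begin{equation}\label{eq:hessian}
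M\succeq\tau\,\Ex[u\otimes u]\qquad\text{and}\qquad M\succeq\frac{\tau}{1+\tau\,\Ex d}\,I.
\end{equation}
In particular, $\Phi_{\phi,\tau}$ is strictly convex. The next lemma locates its minimizer and controls the spread of the associated measure.

\begin{lemma}\label{lem:apriori}
Let $x_0\in X$ and $\eta=\tau\|\phi-d_{x_0}\|_\infty$. Then $\Phi_{\phi,\tau}$ has a unique minimizer $x$, and at this point
\[
\tau\,d(x,x_0)\leq4\eta+2n\qquad\text{and}\qquad\|2+\tau d\|_2\leq12\eta+9n.
\]
\end{lemma}

\begin{proof}
Let $Z(t)=\int_Xe^{-td(x_0,z)}dz$ for $t>h$. Write the area of the sphere of radius $r$ about $x_0$ as $r^{n-1}e^{hr}g(r)$. Then $g$ is nonincreasing, by Bishop's comparison theorem and the fact that $e^{-br}\sinh(br)/(br)$ is nonincreasing. Hence
\[
(t-h)^nZ(t)=\int_0^\infty r^{n-1}e^{-r}g\Big(\frac r{t-h}\Big)\,dr
\]
is nondecreasing in $t$. As $\tau\geq4h$, it follows that
\begin{equation}\label{eq:Z}
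Z(\tau)\leq(11/3)^nZ(3\tau)\qquad\text{and}\qquad Z(\tau/2)\leq11^nZ(3\tau).
\end{equation}

For any $x$, put $R=d(x,x_0)$. The triangle inequality gives
\begin{equation}\label{eq:Phi}
\Phi_{\phi,\tau}(x)\geq\tfrac12e^{\tau R-2\eta}Z(3\tau)\qquad\text{and}\qquad\Phi_{\phi,\tau}(x_0)\leq e^{2\eta}Z(\tau).
\end{equation}
So a minimizer exists, and it is unique by strict convexity. At the minimizer, \eqref{eq:Z} and \eqref{eq:Phi} give $e^{\tau R}\leq2e^{4\eta}(11/3)^n$. Since $n\geq2$, this implies the first claim.

Next, $d(x,z)\leq R+d(x_0,z)$ gives
\[
\Ex\,e^{\tau d/2}\leq\frac{e^{2\eta+3\tau R/2}Z(\tau/2)}{\Phi_{\phi,\tau}(x)}\leq2e^{4\eta+\tau R/2}\,11^n\leq e^{6\eta+4n}.
\]
The function $(1+\log t)^2$ is increasing and concave on $[1,\infty)$. By Jensen's inequality, $\|1+\tau d/2\|_2\leq1+6\eta+4n$, which implies the second claim.
\end{proof}

\subsubsection{Proof of Proposition~\ref{prop:retract}}

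Set $P(d_x)=x$. If $0<D(\phi)\leq\Delta$, let $P(\phi)$ be the minimizer of $\Phi_{\phi,\tau}$ with $\tau=\kappa/D(\phi)$. This exponent is admissible, since $\tau\geq\kappa/\Delta\geq4h$. If $x_0$ attains $D(\phi)$, then Lemma~\ref{lem:apriori} applies with $\eta=\kappa$. Together with $n\leq\kappa$, it gives
\begin{equation}\label{eq:near}
d(P(\phi),x_0)\leq6D(\phi).
\end{equation}
This also holds when $D(\phi)=0$.

Take $\phi,\phi'\in\calN_\Delta$ with $D:=D(\phi)\leq D':=D(\phi')$, and let $x_0,x_0'$ attain these values. Put $\epsilon=\|\phi-\phi'\|_\infty$, so that $D'\leq D+\epsilon$.

\textbf{Case 1: $\epsilon\geq D$.} Here $D'\leq2\epsilon$ and $d(x_0,x_0')\leq D+\epsilon+D'$. By \eqref{eq:near},
\[
d(P(\phi),P(\phi'))\leq7D+7D'+\epsilon\leq22\epsilon.
\]

\textbf{Case 2: $\epsilon<D$.} For $0\leq t\leq1$, put
\[
\phi_t=(1-t)\phi+t\phi'\qquad\text{and}\qquad\tau_t=\kappa\Big(\frac{1-t}{D}+\frac t{D'}\Big).
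\]
Then $\kappa/D'\leq\tau_t\leq\kappa/D$, and $D'<2D$. Consequently,
\begin{equation}\label{eq:path}
\tau_t\geq4h,\qquad\frac{\kappa}{\tau_t}\leq2D,\qquad\frac{|\dot\tau_t|}{\tau_t}\leq\frac\epsilon D,\qquad\tau_t\|\phi_t-d_{x_0}\|_\infty\leq2\kappa.
\end{equation}
The minimizer $x_t$ of $\Phi_{\phi_t,\tau_t}$ is the zero of the vector field
\[
x\longmapsto\int_X\sinh(\tau_td)\,e^{-2\tau_t\phi_t(z)}\,u\,dz.
\]
This field is $C^1$ in $(x,t)$, since a derivative in $t$ adds only a factor $O(1+d)$ to the earlier domination. By \eqref{eq:hessian} and the implicit function theorem, $x_t$ is a $C^1$ path from $P(\phi)$ to $P(\phi')$. Dropping the index $t$ from $x$ and $\tau$, we obtain
\[
M\dot x=-\Ex[\beta u],\qquad\text{where}\quad\beta=\dot\tau\,d-2\tanh(\tau d)\big(\dot\tau\,\phi_t+\tau(\phi'-\phi)\big).
\]
The Cauchy--Schwarz inequality and the first bound in \eqref{eq:hessian} give
\[
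\ip{M\dot x}{\dot x}\leq\|\beta\|_2\,\|\ip u{\dot x}\|_2\leq\|\beta\|_2\sqrt{\ip{M\dot x}{\dot x}/\tau},
\]
where the brackets now denote the metric of $X$. Thus $\ip{M\dot x}{\dot x}\leq\|\beta\|_2^2/\tau$. The second bound in \eqref{eq:hessian} then yields
\begin{equation}\label{eq:speed}
|\dot x|\leq\sqrt{1+\tau\,\Ex d}\;\frac{\|\beta\|_2}{\tau}.
\end{equation}

By \eqref{eq:path}, Lemma~\ref{lem:apriori} applies with $\eta\leq2\kappa$. It gives $\tau d(x,x_0)\leq10\kappa$ and $\|2+\tau d\|_2\leq33\kappa$. Hence $|\phi_t(z)|\leq d(x,z)+12\kappa/\tau$, and
\[
\frac{\|\beta\|_2}{\tau}\leq\frac{|\dot\tau|}{\tau}\,\Big\|3d+\frac{24\kappa}{\tau}\Big\|_2+2\epsilon\leq\frac\epsilon D\cdot\frac{123\,\kappa}{\tau}+2\epsilon\leq248\,\epsilon.
\]
Substituting in \eqref{eq:speed} gives $|\dot x|\leq248\sqrt{33\kappa}\,\epsilon\leq1500\sqrt\kappa\,\epsilon$. Integration over $t$ completes the proof. \qed

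\section{Conclusion}\label{sec:conclusion}

We proved that hyperbolic $n$-space has the same Lipschitz extension constant as Euclidean $n$-space. The extension is the zero of a strongly monotone field built from signed distances to hyperplanes, and it also has the optimal energy density. For pinched negative curvature, a barycenter with a variable exponent gives the optimal order $\sqrt n$.

We do not know whether the dependence on $b$ in Corollary~\ref{cor:pinched} can be removed, or whether $\Lambda(X)=O(\sqrt n)$ for all Hadamard manifolds. Lemma~\ref{lem:nest} relies on totally geodesic hypersurfaces, so our method also leaves open the exact constant of complex hyperbolic space.

\appendix
\section{Proofs of the Lower Bounds}\label{sec:lower}

\begin{lemma}\label{lem:lower}
Every $n$-dimensional Hadamard manifold $X$ satisfies $\Lambda(X)\geq\lambda_n$.
\end{lemma}

\begin{proof}
Let $L>\Lambda(X)$, and let $f:A\to\R^n$ be $1$-Lipschitz with $A\subset Y$. By Theorem~\ref{thm:euclid}, it suffices to find an $L$-Lipschitz extension of $f$.

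Suppose first that $Y$ is finite, and identify $\R^n$ with $T_pX$ for some $p\in X$. As $\epsilon\to0$, the map $\exp_p$ is $(1+o(1))$-bi-Lipschitz on balls of radius $O(\epsilon)$. Thus $\exp_p(\epsilon f)$ has a $(1+o(1))\epsilon L$-Lipschitz extension $F_\epsilon:Y\to X$, whose values lie within $O(\epsilon)$ of $p$. The maps $\epsilon^{-1}\exp_p^{-1}\circ F_\epsilon$ extend $f$ and are $(1+o(1))L$-Lipschitz. A subsequence converges to an $L$-Lipschitz extension.

For general $Y$, fix $q_0\in A$ and consider the compact product, over $y\in Y$, of the closed balls of radius $L\,d(q_0,y)$ about $f(q_0)$. The conditions that define an $L$-Lipschitz extension are closed. By the finite case, any finitely many of them can be met. Hence all of them can.
\end{proof}

\begin{proof}[Optimality in Corollary~\ref{cor:equiv}]
Let $L'<\lambda_n$. By Lemma~\ref{lem:lower}, some $1$-Lipschitz map $f:A\to\Hn$, with $A\subset Y$, has no $L'$-Lipschitz extension. Let $G$ be the free product of groups of order two, with generators $\iota_q$ indexed by $q\in A$. Let $\rho(\iota_q)$ be the point reflection at $f(q)$.

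Form $\hat Y$ from the copies $\{g\}\times Y$, $g\in G$, by identifying $(g,q)$ with $(g\iota_q,q)$ for $q\in A$, and give it the gluing metric. The copies are glued along a tree, so each embeds isometrically, and $G$ acts isometrically on $\hat Y$. The map $(g,q)\mapsto\rho(g)f(q)$ is well defined on the set of gluing points. It is $1$-Lipschitz, because the distance between two gluing points is a sum of distances between gluing points in successive copies. The hypothesis of the corollary therefore holds with $L=1$, $C_0=0$, $y_0=(e,q_0)$ and $p_0=f(q_0)$, for any $q_0\in A$.

An equivariant map $\hat Y\to\Hn$ sends $(e,q)$ to the unique fixed point $f(q)$ of $\rho(\iota_q)$. Its restriction to $\{e\}\times Y$ extends $f$, so it is not $L'$-Lipschitz.
\end{proof}

\begin{proof}[Optimality in Corollary~\ref{cor:select}]
Let $S$ be an $L$-Lipschitz selection. In the Klein model, hyperbolic and Euclidean convexity agree, and the two metrics agree up to a factor $1+o(1)$ near the origin. For a nonempty compact convex $K\subset\R^n$ and small $\epsilon$, the point $\epsilon^{-1}S(\epsilon K)$ lies in $K$. Its limit along a fixed ultrafilter as $\epsilon\to0$ defines an $L$-Lipschitz selection in $\R^n$. Theorem~\ref{thm:euclid} gives $L\geq\lambda_n$.
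\end{proof}

\begin{thebibliography}{99}

\bibitem{Basso} G.~Basso. Lipschitz extension theorems with explicit constants. \emph{Anal. Geom. Metr. Spaces} 12 (2024).

\bibitem{BCG} G.~Besson, G.~Courtois and S.~Gallot. Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative. \emph{Geom. Funct. Anal.} 5 (1995), 731--799.

\bibitem{BH} M.~R. Bridson and A.~Haefliger. \emph{Metric Spaces of Non-Positive Curvature}. Springer, 1999.

\bibitem{BI} D.~Burago and S.~Ivanov. Area minimizers and boundary rigidity of almost hyperbolic metrics. \emph{Duke Math. J.} 162 (2013), 1205--1248.

\bibitem{Grunbaum} B.~Gr\"unbaum. Projection constants. \emph{Trans. Amer. Math. Soc.} 95 (1960), 451--465.

\bibitem{GK} F.~Gu\'eritaud and F.~Kassel. Maximally stretched laminations on geometrically finite hyperbolic manifolds. \emph{Geom. Topol.} 21 (2017), 693--840.

\bibitem{Isbell} J.~R. Isbell. Six theorems about injective metric spaces. \emph{Comment. Math. Helv.} 39 (1964), 65--76.

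\bibitem{Kovalev} L.~V. Kovalev. Sharp Lipschitz retraction constants for hyperspaces of convex sets. arXiv:2612.09350, 2026.

\bibitem{Lang} U.~Lang. Injective hulls of certain discrete metric spaces and groups. \emph{J. Topol. Anal.} 5 (2013), 297--331.

\bibitem{LPS} U.~Lang, B.~Pavlovi\'c and V.~Schroeder. Extensions of Lipschitz maps into Hadamard spaces. \emph{Geom. Funct. Anal.} 10 (2000), 1527--1553.

\bibitem{LSch} U.~Lang and T.~Schlichenmaier. Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions. \emph{Int. Math. Res. Not.} (2005), 3625--3655.

\bibitem{LS} U.~Lang and V.~Schroeder. Kirszbraun's theorem and metric spaces of bounded curvature. \emph{Geom. Funct. Anal.} 7 (1997), 535--560.

\bibitem{LN} J.~R. Lee and A.~Naor. Extending Lipschitz functions via random metric partitions. \emph{Invent. Math.} 160 (2005), 59--95.

\bibitem{Lindenstrauss} J.~Lindenstrauss. On nonlinear projections in Banach spaces. \emph{Michigan Math. J.} 11 (1964), 263--287.

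\bibitem{McShane} E.~J. McShane. Extension of range of functions. \emph{Bull. Amer. Math. Soc.} 40 (1934), 837--842.

\bibitem{PY} K.~Przes{\l}awski and D.~Yost. Continuity properties of selectors and Michael's theorem. \emph{Michigan Math. J.} 36 (1989), 113--134.

\bibitem{Rieffel} M.~A. Rieffel. Lipschitz extension constants equal projection constants. \emph{Contemp. Math.} 414 (2006), 147--162.

\bibitem{Rutovitz} D.~Rutovitz. Some parameters associated with finite-dimensional Banach spaces. \emph{J. London Math. Soc.} 40 (1965), 241--255.

\end{thebibliography}

\end{document}
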